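\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PA}{\mathrm{PA}}
\newcommand{\IS}[1]{\mathrm{I}\Sigma_{#1}}
\newcommand{\BS}[1]{\mathrm{B}\Sigma_{#1}}
\newcommand{\EA}{\mathrm{I}\Delta_0+\mathrm{exp}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\leT}{\le_{\mathrm{T}}}
\newcommand{\lew}{\le_{\mathrm{w}}}
\newcommand{\leS}{\le_{\Sc}}
\newcommand{\rs}{{\upharpoonright}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title{The Sacks density theorem is not provable\\ from $\Sigma_1$-induction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a model of $\IS1$ that has a maximal incomplete recursively enumerable degree. Thus $\IS1$ does not prove the Sacks density theorem.
\end{abstract}

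\section{Introduction}

Reverse recursion theory measures the induction needed to prove theorems about the recursively enumerable (r.e.) degrees.
For finite injury arguments the natural base theory is $\IS1$; for instance, Mytilinaios~\cite{My} proved the Sacks splitting theorem there.
Infinite injury arguments often need more.
Chong/Qian/Slaman/Yang~\cite{CQSY} showed that the existence of a minimal pair is equivalent to $\IS2$ over $\BS2$.

What is needed for the density theorem of Sacks~\cite{Sacks}, which says that between two r.e.\ degrees $\mathbf{d}<\mathbf{c}$ there is always a third?
Although its proof is an infinite injury argument, Shore's blocking method makes it work under weak hypotheses.

\begin{thm}[Shore~\cite{Shore}]
For every admissible ordinal $\alpha$, the $\alpha$-r.e.\ degrees are dense.
\end{thm}

\begin{thm}[Groszek/Mytilinaios/Slaman~\cite{GMS}]
The density theorem holds in every model of $\BS2$.
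\end{thm}

Admissibility is the set-theoretic counterpart of $\IS1$, so these results suggest that $\IS1$ might be enough.
To our knowledge, this question has been open since \cite{GMS}.
We answer it negatively: there is a model of $\IS1$ in which $\mathbf{0}'$ is a minimal cover of an r.e.\ degree.
The model can be taken to satisfy all true $\Pi_2$-sentences, and density fails in it for both of the usual versions of Turing reducibility.

The method has a parallel in the proof of the conservation theorem of Slaman/Yokoyama~\cite{SY} for Ramsey's theorem.
They run a recursion in a jump oracle whose steps may exhaust only a proper cut, and they adapt Shore's blocking so that each step disposes of a whole block of formulas.
We use a similar recursion to produce the model itself, and we let the blocks follow a schedule which tends to infinity very slowly.
For background on the subject, see \cite{CLY,HP,Kaye}.

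\section{The failure of density}

Let $M\models\EA$.
A relation on $M$ is \emph{r.e.}\ if it is $\Sigma_1$-definable with parameters.
A set $X\subseteq M$ is \emph{regular} if $X\rs s$ is coded in $M$ for all $s\in M$; we regard $X\rs s$ as a binary string of length $s$.
A relation $R$ is \emph{r.e.\ in} a regular set $Y$ if there is an r.e.\ relation $\Psi$ such that $R(x)\leftrightarrow\exists s\,\Psi(x,Y\rs s)$.
For regular $X$ and $Y$, we write
\begin{itemize}
\item[] $X\lew Y$ if $X$ and $M\setminus X$ are both r.e.\ in $Y$,
\item[] $X\leT Y$ if the set $\{X\rs s: s\in M\}$ is r.e.\ in $Y$.
\end{itemize}
These are the usual pointwise and setwise Turing reducibilities, restricted to regular sets.
The second implies the first, but they need not agree in models of $\IS1$ \cite{GS}.
If $X\leT Y$, then everything r.e.\ in $X$ is r.e.\ in $Y$, so $\leT$ is transitive.

By an \emph{elementary} function we mean a Kalm\'ar elementary function, possibly with parameters.
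Fix a universal r.e.\ set $K$ with an elementary enumeration $K_0=\emptyset\subseteq K_1\subseteq\cdots$ by finite sets.
Provably in $\EA$, every r.e.\ set is the preimage of $K$ under an elementary function.
In a model of $\IS1$, every r.e.\ set $X$ is regular and satisfies $X\leT K$.

Here is the main result.

\begin{thm}\label{thm:main}
Let $T$ be a consistent extension of $\PA$.
There are a countable model $M$ of $\IS1$ and of the $\Pi_2$-consequences of $T$, and an r.e.\ set $D\subseteq M$, such that
\begin{enumerate}
\item $K\not\lew D$, and
\item if $X$ is regular and $D\lew X\leT K$, then $X\leT D$ or $K\leT X$.
\end{enumerate}
\end{thm}

In particular, no r.e.\ set of $M$ lies strictly between $D$ and $K$, whichever reducibility is used.
Taking $T$ to be true arithmetic, we see that the density theorem does not follow from $\IS1$ together with all true $\Pi_2$-sentences.

We will obtain Theorem~\ref{thm:main} from a description of the whole interval between $D$ and $K$ in terms of subsets of $\omega$.
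Recall that a \emph{Scott set} is a nonempty family $\Sc\subseteq\mathcal{P}(\omega)$ which is closed under join and relative recursiveness, and contains a path through each infinite binary tree belonging to it.
For $V,V'\subseteq\omega$, write $V\leS V'$ if $V$ is recursive, in the ordinary sense, in $V'\oplus Z$ for some $Z\in\Sc$.
Functions on $\omega$ are identified with their graphs.

\begin{thm}\label{thm:construction}
Let $T$ be a complete consistent extension of $\PA$, let $\Sc$ be a countable Scott set with $T\in\Sc$, and let $W\subseteq\omega$ be infinite and r.e.\ in a member of $\Sc$.
Then there are a countable model $M$ of $\IS1$ and of the $\Pi_2$-sentences in $T$, and an r.e.\ set $D\subseteq M$, with the following properties.
\begin{enumerate}
\item For regular $X$, $D\lew X$ implies $D\leT X$, and $X\lew D$ implies $X\leT D$.
\item The $\leT$-degrees of the regular sets $X$ with $D\leT X\leT K$ are order-isomorphic to the $\leS$-degrees of the sets $V\subseteq\omega$ with $V\leS W$.
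\end{enumerate}
\end{thm}

The proof occupies Section~\ref{sec:construction}.
To apply the theorem we need a Scott set over which $W$ is minimal.
It is obtained in a standard way from the following basis theorem.

\begin{thm}[Jockusch/Soare~\cite{JS}]\label{thm:JS}
Let $W,Z\subseteq\omega$, and suppose that $W$ is not recursive in $Z$.
Then every infinite $Z$-recursive binary tree has a path $P$ such that $W$ is not recursive in $Z\oplus P$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $T$ is complete.
Let $W$ be the Turing jump of $T$.
We choose sets $Z_0=T,Z_1,Z_2,\dots$, none of which computes $W$.
By the usual bookkeeping, each of the following objects is treated at some step $n\ge m$.
\begin{itemize}
\item An infinite binary tree recursive in $Z_m$. We put $Z_{n+1}=Z_n\oplus P$, where $P$ is a path given by Theorem~\ref{thm:JS}.
\item A set $V$ recursive in $W\oplus Z_m$. We put $Z_{n+1}=Z_n\oplus V$ if this set does not compute $W$, and $Z_{n+1}=Z_n$ otherwise.
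\end{itemize}
Let $\Sc$ consist of the sets recursive in some $Z_n$.
Then $\Sc$ is a countable Scott set, $T\in\Sc$ and $W\notin\Sc$.
Moreover, if $V\leS W$, then either $V\in\Sc$ or $W\leS V$.
So there are exactly two $\leS$-degrees below that of $W$, counting the degree of $W$ itself.

Take $M$ and $D$ from Theorem~\ref{thm:construction}.
By its second clause, $K\not\leT D$, and every regular $X$ with $D\leT X\leT K$ has the degree of $D$ or of $K$.
Its first clause allows us to replace $\leT$ by $\lew$ where required.
\end{proof}

\section{Construction}\label{sec:construction}

We now prove Theorem~\ref{thm:construction}.
Working in a model $N$ of $\PA$, we define numbers $a_0<a_1<\cdots$ by a movable marker construction, and we let $M$ be the cut determined by the first $\omega$ of them.
Step $k$ is responsible for the block of $\Sigma_1$-statements with codes below $a_{h(k)}$: none of them may acquire its first witness between $a_{k-1}$ and $a_k$.
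Since $h$ tends to infinity on $\omega$, every block is eventually settled in $M$, and this gives $\IS1$.
The set $D$ records the numbers $a_k$.
To compute $K$ from $D$ one also has to know when $h$ has passed a given value for good, and we choose $h$ so that this information is exactly $W$.

Besides the blocking of \cite{Shore}, which is also adapted in \cite{SY}, the argument owes ideas to three earlier works.
Mytilinaios/Slaman~\cite{MS} controlled the r.e.\ degrees of a model through the subsets of $\omega$ that it codes.
Chong/Mourad~\cite{CM} used coding on a definable cut to analyze the degree of the cut, and Lemma~\ref{lem:guide} below is in the spirit of their coding lemma.
Friedman~\cite{Fr} compared degrees by their rates of growth along a short cofinal sequence, in $\alpha$-recursion theory.

Fix $T$, $\Sc$ and $W$ as in the theorem.
Let $w\in\Sc$ be a one-to-one function from $\omega$ onto $W$, and put
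\[
h(k)=\min\{w(k),\max\{k-2,0\}\},\qquad g(i)=\max\bigl(\{i+1\}\cup\{k: w(k)<i\}\bigr).
\]
Then $h\in\Sc$, $g\leS W$, and
\begin{equation}\label{eq:g}
h(k)\ge i\quad\text{whenever } i,k\in\omega \text{ and } k>g(i).
\end{equation}
The ambient model is supplied by the following theorem; see also \cite[Chapter~13]{Kaye}.

\begin{thm}[Scott~\cite{Scott}]
If $\Sc$ is a countable Scott set and $T\in\Sc$ is a complete consistent extension of $\PA$, then $T$ has a countable nonstandard model $N$ whose standard system is $\Sc$.
\end{thm}

Fix such an $N$.
Thus $\Sc$ is the family of traces on $\omega$ of the sets coded in $N$, or equivalently of the sets definable in $N$ with parameters.

Let $q\in N$ code a set whose trace on $\omega$ is the graph of $h$.
We extend $h$ to $N$ by letting $h(k)$ be the least $y\le\max\{k-2,0\}$ such that $\langle k,y\rangle$ belongs to this set, and $0$ if there is none.
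The extension is elementary in $q$, and $h(k)\le\max\{k-2,0\}$ for all $k\in N$.

Consider the sentences $\forall v\exists y\,\theta(v,y)$ with $\theta\in\Delta_0$.
Those belonging to $T$ form a set in $\Sc$.
By overspill, they are all contained in some $N$-finite set $\Gamma$ of sentences of this form, each of which is true according to the $\Pi_2$ truth predicate of $N$.
Put $p=\langle q,\Gamma\rangle$, and note that $p$ is nonstandard.
Say that $s$ is \emph{far from} $x$ if $s>p$, $s>2^x$, and for every sentence $\forall v\exists y\,\theta(v,y)$ in $\Gamma$ and every $v\le x$ there is $y\le s$ with $\theta(v,y)$.
This relation is elementary in $p$ and is preserved when $s$ increases.
By collection in $N$, for every $x$ some $s$ is far from $x$.

\begin{defi}[markers]
We define in $N$, for each stage $s$, a sequence $0=b_0<b_1<\dots<b_m\le s$, and we call $b_k$ the \emph{position of marker $k$}.
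At stage $0$ the sequence is $(0)$.

Let $s>0$, and let $(b_0,\dots,b_m)$ be the sequence left by stage $s-1$.
For $1\le k\le m+1$, say that \emph{step $k$ protects} a number if that number is less than $b_{h(k)}$.
Note that step $1$ protects nothing.
Let $x$ be the least element of $K_s\setminus K_{s-1}$, if there is one.
\begin{enumerate}
\item[(a)] Suppose that $x$ exists and step $m+1$ protects $x$.
Take the largest $k$ with $1\le k\le m$ such that step $k$ does not protect $x$.
The new sequence is $(b_0,\dots,b_{k-1},s)$.
We say that marker $k$ is \emph{moved} and that markers $k+1,\dots,m$ are \emph{removed}.
\item[(b)] Suppose that (a) does not apply and $s$ is far from $b_m$.
The new sequence is $(b_0,\dots,b_m,s)$.
We say that marker $m+1$ is \emph{appended}.
\item[(c)] In all other cases the sequence is unchanged.
\end{enumerate}
A marker is \emph{placed} when it is moved or appended.
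Marker $0$ is placed at stage $0$ only.
\end{defi}

The sequence at stage $s$ is an elementary function of $s$ and $p$.

\begin{lem}[in $N$]\label{lem:markers}
For every $k$ there is a last stage $a_k$ at which marker $k$ is placed, and the marker is not removed after this stage.
If $k\ge1$, then $a_k$ is far from $a_{k-1}$, and no number below $a_{h(k)}$ enters $K$ at a stage in $(a_{k-1},a_k]$.
\end{lem}

\begin{proof}
We prove the first assertion by induction on $k$.
It is clear for $k=0$, so let $k\ge 1$ and assume it for $k-1$.
After stage $a_{k-1}$ no marker with index less than $k$ is placed, since otherwise marker $k-1$ would be moved or removed.
At the end of stage $a_{k-1}$ the sequence is $(a_0,\dots,a_{k-1})$.
As long as it stays so, case (a) cannot occur.
Hence marker $k$ is appended at the first later stage which is far from $a_{k-1}$, and it is never removed afterwards.
If it is subsequently moved on account of a number $x$, then step $k+1$ protects $x$.
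As $h(k+1)\le k-1$, this gives $x<a_{k-1}$.
The stages at which numbers below $a_{k-1}$ enter $K$ are bounded in $N$, so marker $k$ is placed for a last time.

For the second assertion, we show by induction on $s$ that the sequence $(b_0,\dots,b_m)$ at the end of stage $s$ has the following properties, where $b_{m+1}$ stands for $s$.
\begin{itemize}
\item[$(\ast)$] For $1\le k\le m$, $b_k$ is far from $b_{k-1}$. For $1\le k\le m+1$, no number below $b_{h(k)}$ enters $K$ at a stage in $(b_{k-1},b_k]$.
\end{itemize}
In cases (b) and (c), no number protected by step $m+1$ enters $K$ at stage $s$, so $(\ast)$ is preserved.
In case (a), let $x$ and $k$ be as in the definition, and let the $b_j$ be the old positions.
Since $s>b_k$, the stage $s$ is far from $b_{k-1}$.
For $k<j\le m+1$ we have $b_{h(k)}\le x<b_{h(j)}$.
By $(\ast)$ for stage $s-1$ and for steps $k,\dots,m+1$, no number below $b_{h(k)}$ entered $K$ at a stage in $(b_{k-1},s-1]$.
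None enters at stage $s$ either, because $x$ is the least number that does.
Marker $h(k)$ keeps its position, so $(\ast)$ is again preserved.

Finally, apply $(\ast)$ at stage $a_k$, when the sequence is $(a_0,\dots,a_k)$.
\end{proof}

The function $k\mapsto a_k$ is definable in $N$ and strictly increasing.
Two consequences of the proof will be used repeatedly.
First, marker $k$ never has a position greater than $a_k$.
Second, the sequence $(a_0,\dots,a_k)$ is an elementary function of $a_k$, since it is the sequence at stage $a_k$.

Now put
\[
M=\{x\in N: x\le a_k\text{ for some }k\in\omega\},\qquad
D=M\cap\{\langle k,x\rangle: x<a_k\}.
\]
The cut $M$ contains $p$ and is closed under exponentiation.
So $M\models\EA$, and elementary functions with parameters in $M$ have the same values in $M$ and in $N$.
From now on, r.e.\ sets and reducibilities are understood in $M$.
In particular, $K$ denotes $\bigcup_{s\in M}K_s$.
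If $\Psi$ is an r.e.\ relation, then $\Psi_t$ denotes the $\Delta_0$ relation obtained by bounding its existential quantifier by $t$.

\begin{lem}\label{lem:model}
$M$ satisfies $\IS1$ and all $\Pi_2$-sentences in $T$, and $D$ is r.e.
For every $i\in\omega$,
\begin{equation}\label{eq:K}
K\rs a_i=K_{a_{g(i)}}\rs a_i .
\end{equation}
\end{lem}

\begin{proof}
Each $a_{k+1}$ is far from $a_k$, so $M$ satisfies the standard sentences in $\Gamma$, and therefore all $\Pi_2$-sentences in $T$.

Let $k>g(i)$ be standard.
By \eqref{eq:g} and Lemma~\ref{lem:markers}, no number below $a_i$ enters $K$ at a stage in $(a_{k-1},a_k]$.
These intervals cover the part of $M$ above $a_{g(i)}$, which proves \eqref{eq:K}.
Thus $K$ is regular.
Every r.e.\ set is an elementary preimage of $K$, so every r.e.\ set is regular, and $\IS1$ follows from $\Delta_0$-induction.

We claim that $\langle k,x\rangle\in D$ if and only if a marker with index at most $k$ is placed at some stage $s\in M$ with $s>x$.
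If $k$ is standard, this holds because $a_k$ is the last stage at which such a marker is placed.
If $k$ is nonstandard, both sides hold for every $x\in M$.
Hence $D$ is r.e.
\end{proof}

Our next task is to compare sets above $D$ by the subsets of $\omega$ which they compute.
For a regular set $Y$ with $D\lew Y$, put
\[
\R(Y)=\{V\subseteq\omega: \text{$V$ and $\omega\setminus V$ are r.e.\ in $Y$}\}.
\]

\begin{lem}\label{lem:ideal}
Let $Y$ be regular with $D\lew Y$.
Then $\omega$ and $\{\langle k,a_k\rangle: k\in\omega\}$ are r.e.\ in $Y$.
The family $\R(Y)$ contains $\Sc$, and it is closed under join and downward closed under $\leS$.
\end{lem}

\begin{proof}
For $k,y\in M$, we have $k\in\omega$ and $y=a_k$ exactly when
\[
\langle k,y\rangle\notin D\ \wedge\ (y=0\vee\langle k,y-1\rangle\in D).
\]
This proves the first assertion.
Each member of $\Sc$ is the trace on $\omega$ of a set coded in $N$.
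Truncating the code at a nonstandard point of $M$, we may take it in $M$.
Hence $\Sc\subseteq\R(Y)$.

Closure under join is clear.
Let $V\in\R(Y)$.
A standard string $\sigma$ is an initial segment of $V$ if and only if there is $s\in M$ such that all bits of $\sigma$ are confirmed within $s$ steps from $Y\rs s$.
No collection is needed here, as there are only finitely many bits.
Since $\omega$ is r.e.\ in $Y$, the set of standard initial segments of $V$ is r.e.\ in $Y$.
By searching through these strings and through standard computations, we see that every set recursive in $V$ belongs to $\R(Y)$.
\end{proof}

\begin{defi}[guide]
An \emph{array} is a function $\xi\colon\omega\times\omega\to M$ of the form $\xi(i,u)=G(i,u,a_{i+u})$, where $G$ is elementary with parameters in $M$.
A function $f\colon\omega\to\omega$ is a \emph{guide} for $X\subseteq M$ if there is an array $\xi$ such that $\xi(i,f(i))=X\rs a_i$ for all $i\in\omega$.
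\end{defi}

The value $\xi(i,u)$ may thus depend on all of $a_0,\dots,a_{i+u}$.
A set with a guide is regular.
By \eqref{eq:K}, $g$ is a guide for $K$.
The zero function is a guide for $D$.
Indeed, a pair $\langle k,x\rangle<a_i$ belongs to $D$ if and only if either $k\ge i$, or $k<i$ and $x<a_k$.

\begin{lem}\label{lem:guide}
Let $f$ be a guide for $X$.
\begin{enumerate}
\item If $Y$ is regular, $D\lew Y$ and $f\in\R(Y)$, then $X\leT Y$.
\item If $D\lew X$, then $V\leS f$ for every $V\in\R(X)$.
\item If $D\lew X$, then $X$ has a guide $f_X$ such that $\R(X)=\{V: V\leS f_X\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi$ be an array witnessing that $f$ is a guide.

1. A string is an initial segment of $X$ if and only if it is an initial segment of $\xi(i,u)$ for some $i,u\in\omega$ with $f(i)=u$.
By Lemma~\ref{lem:ideal}, this condition is r.e.\ in $Y$.

2. Let $\Psi$ be an r.e.\ relation such that $n\in V\leftrightarrow\exists s\,\Psi(n,X\rs s)$.
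For $n,i,u,j\in\omega$, let $E(n,i,u,j)$ say that $\Psi_{a_j}(n,\sigma)$ holds for some initial segment $\sigma$ of $\xi(i,u)$.
Since $k\mapsto a_k$ is definable in $N$, the relation $E$ is the trace on $\omega$ of a relation definable in $N$.
So $E\in\Sc$.
The standard-indexed $a_k$ are cofinal in $M$, and hence
\[
n\in V\iff \exists i,j\in\omega\ E(n,i,f(i),j).
\]
Thus $V$ is r.e.\ in $E\oplus f$ in the ordinary sense.
The same argument applies to $\omega\setminus V$, so $V\leS f$.

3. By Lemma~\ref{lem:ideal}, the set $\{\langle i,u\rangle\in\omega:\xi(i,u)=X\rs a_i\}$ belongs to $\R(X)$.
Let $f_X(i)$ be the least $u$ such that $\langle i,u\rangle$ is in this set.
Then $f_X$ is a guide for $X$, and $f_X\in\R(X)$.
One inclusion now follows from Lemma~\ref{lem:ideal}, and the other from part 2 applied to $f_X$.
\end{proof}

\begin{lem}\label{lem:below}
Every regular set $X\leT K$ has a guide.
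\end{lem}

\begin{proof}
Let $\Psi$ be an r.e.\ relation such that $\sigma$ is an initial segment of $X$ if and only if $\exists s\,\Psi(\sigma,K\rs s)$.
For $u=\langle l,k,j\rangle$, let $\xi(i,u)$ be the least string $\sigma$ of length $a_i$ such that $\Psi_{a_j}(\sigma,\tau)$ holds for some initial segment $\tau$ of $K_{a_k}\rs a_l$.
Let it be the empty string if there is no such $\sigma$.
Since $l,k,j\le u$, this is an array.
Given $i$, take $l,j\in\omega$ sufficiently large and $k=g(l)$.
Then $\xi(i,u)=X\rs a_i$ by \eqref{eq:K}.
\end{proof}

So far we have used only that $h$ tends to infinity.
We now use its late returns to small values.
If $h(k)$ is small, then marker $k$ can be removed only a few times, and so $K$ can tell when it is appended for the last time.

\begin{lem}\label{lem:W}
$\R(K)=\{V: V\leS W\}$.
\end{lem}

\begin{proof}
Since $g$ is a guide for $K$ and $g\leS W$, Lemma~\ref{lem:guide}.2 gives the inclusion from left to right.
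For the converse, it suffices by Lemma~\ref{lem:ideal} to show that $W\in\R(K)$.

Let $C_s$ be the set of pairs $\langle k,n\rangle$ such that $n\ge1$ and marker $k$ has been appended at least $n$ times by the end of stage $s$.
The set $C=\bigcup_{s\in M}C_s$ is r.e., so $C\leT K$.
For $i\in\omega$, let $r(i)$ be the least $j\in\omega$ such that
\[
C\rs a_{i+2}=C_{a_j}\rs a_{i+2}.
\]
Such a $j$ exists because $M\models\IS1$, and $r\in\R(K)$ by Lemma~\ref{lem:ideal}.

Suppose that $k\in\omega$, $w(k)=i$ and $k\ge i+2$, so that $h(k)=i$.
We show that $k\le r(i)$.
Whenever marker $k$ is removed, a marker with smaller index is moved on account of some number $x$.
By the maximal choice in case (a), step $k$ protects $x$, and so $x<a_i$.
Each number enters $K$ only once, so marker $k$ is removed at most $a_i$ times.
Hence the total number $n$ of times it is appended is at most $a_i+1$.
As $k$ is standard and $a_{i+1}$ is not,
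\[
\langle k,n\rangle\le(k+n+1)^2\le(2a_{i+1})^2<2^{a_{i+1}}<a_{i+2}.
\]
Marker $k$ is absent at the end of stage $a_{k-1}$ and present from stage $a_k$ on.
So it is appended for the $n$-th time at a stage $t\in(a_{k-1},a_k]$, and $\langle k,n\rangle$ enters $C$ at stage $t$.
It follows that $a_{r(i)}\ge t>a_{k-1}$, that is, $k\le r(i)$.

Therefore $i\in W$ if and only if $w(k)=i$ for some $k\le\max\{i+1,r(i)\}$.
So $W\leS r$, and $W\in\R(K)$.
\end{proof}

\begin{lem}\label{lem:weak}
If $X$ is regular and $X\lew D$, then $X\leT D$.
\end{lem}

\begin{proof}
Let $\Psi^1$ and $\Psi^0$ enumerate $X$ and $M\setminus X$ from $D$.
Put $D^*=\{\langle k,x\rangle\in N: x<a_k\}$, so that $D^*$ is definable in $N$ and $D^*\cap M=D$.
For $i\in\omega$ and $j\in N$, consider the statement
\[
\forall x<a_i\ \exists s\le a_j\ \bigl(\Psi^0_{a_j}(x,D^*\rs s)\vee\Psi^1_{a_j}(x,D^*\rs s)\bigr).
\]
It holds in $N$ for every nonstandard $j$, because then $a_j$ lies above $M$.
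By the least number principle in $N$, it also holds for some standard $j$.
For standard $j$ it refers only to $D\rs a_j$, and the computations that it provides determine $X\rs a_i$ correctly.
Searching for such $i,j\in\omega$ with the help of Lemma~\ref{lem:ideal}, we enumerate the initial segments of $X$ from $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
The model $M$ is countable, and by Lemma~\ref{lem:model} it satisfies the required theory and $D$ is r.e.
The zero function is a guide for $D$, so Lemma~\ref{lem:guide}.1 shows that $D\lew X$ implies $D\leT X$ for regular $X$.
Together with Lemma~\ref{lem:weak}, this proves the first clause.

For the second clause, let $\mathcal{I}$ be the family of regular sets $X$ with $D\leT X\leT K$.
By Lemmas~\ref{lem:below} and~\ref{lem:guide}.3, each $X\in\mathcal{I}$ has a guide $f_X$ with $\R(X)=\{V:V\leS f_X\}$.
Since $\R(X)\subseteq\R(K)$, Lemma~\ref{lem:W} gives $f_X\leS W$.
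For $X,Y\in\mathcal{I}$ we have
\[
X\leT Y\ \Longrightarrow\ \R(X)\subseteq\R(Y)\ \Longrightarrow\ f_X\leS f_Y\ \Longrightarrow\ f_X\in\R(Y)\ \Longrightarrow\ X\leT Y,
\]
where the last implication is Lemma~\ref{lem:guide}.1.
So $X\mapsto f_X$ induces an order embedding of degrees.

It remains to see that the embedding is onto.
Given $V\leS W$, put
\[
X=D\oplus\{a_k: k\in V\}.
\]
The string $X\rs a_i$ is an elementary function of $(a_0,\dots,a_i)$ and $V\rs i$.
Hence the function sending $i$ to the code of $V\rs i$ is a guide for $X$.
This function belongs to $\R(K)$ by Lemma~\ref{lem:W}, so $X\leT K$ by Lemma~\ref{lem:guide}.1.
Clearly $D\leT X$, and thus $X\in\mathcal{I}$.
Lemma~\ref{lem:guide}.2 gives $f_X\leS V$.
Conversely, for $k\in\omega$ we have $k\in V$ if and only if $2a_k+1\in X$.
So $V\in\R(X)$, and $V\leS f_X$.
\end{proof}

\end{document}
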